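\documentclass[a4paper,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{hyperref}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\s{\sigma}
\def\<{\langle}
\def\>{\rangle}
\def\tW{\tilde W}
\def\ud{\underline}
\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BG}{\mathbb G}
\newcommand{\BJ}{\mathbb J}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
\newcommand{\CI}{\mathcal I}
\newcommand{\CK}{\mathcal K}
\newcommand{\CO}{\mathcal O}
\newcommand{\bs}{\mathbf s}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\de}{\mathrm{def}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\lI}{\ell_{\mathrm I}}
\newcommand{\lII}{\ell_{\mathrm{II}}}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
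\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Irreducible components in the shrunken Weyl chambers]{All Irreducible Components of Affine Deligne-Lusztig Varieties in the Shrunken Weyl Chambers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Affine Deligne-Lusztig varieties $X_w(b)$ in the affine flag variety need not be equidimensional, and the Deligne-Lusztig reduction method only identifies their irreducible components of top dimension. We determine the irreducible components of all dimensions, for every $w$ in the shrunken Weyl chambers and every $b$, for unramified groups in equal and mixed characteristic.

The answer is controlled by finitely many Deodhar cells, which we call essential and which do not depend on $b$. Every component has a very special parahoric stabilizer. We prove that the essential cells do not depend on the local field either. Hence the number of orbits of components of each dimension, and in particular the equidimensionality of $X_w(b)$, depends only on root-theoretic data.
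\end{abstract}

\maketitle

\section{Introduction}

A classical Deligne-Lusztig variety \cite{DL} is smooth, and the finite group of Lie type permutes its irreducible components transitively. For the affine analogues, which Rapoport \cite{Ra} introduced in order to describe special fibres of Shimura varieties, finding the irreducible components is one of the basic problems of the theory.

Let $F$ be a non-archimedean local field with residue field $\BF_q$, let $L$ be the completion of its maximal unramified extension, and let $\s$ be the Frobenius. Let $G$ be an unramified group over $F$. As usual for questions on the geometry of these varieties, we take $G$ to be adjoint. Fix a $\s$-stable Iwahori subgroup $\CI$ inside a hyperspecial subgroup $\CK\subseteq G(L)$. For $b\in G(L)$ and $w$ in the Iwahori-Weyl group $\tW$, the affine Deligne-Lusztig variety
\[
X_w(b)=\{g\CI\in G(L)/\CI\mid g^{-1}b\s(g)\in \CI w\CI\}
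\]
carries an action of the $\s$-centralizer $\BJ_b(F)$ of $b$.

For the analogous varieties $X_\mu(b)\subseteq G(L)/\CK$ the problem is solved. They are equidimensional, and by the Chen-Zhu conjecture, proved by Nie \cite{Nie} and Zhou-Zhu \cite{ZZ}, their orbits of components are counted by a weight multiplicity $\dim V_\mu(\lambda_b)$ of the dual group.

In the affine flag variety, equidimensionality fails. This was discovered by G\"ortz-He \cite[\S5]{GH}; see also \cite{TV}. The Deligne-Lusztig reduction method cuts $X_w(b)$ into pieces of known dimension, and this determines the components of top dimension \cite{He14,HeCDM}. Explicit formulas for their number were obtained under regularity assumptions by Schremmer \cite{Sch} and Sadhukhan \cite{Sad}. There are no further components if $w$ is cordial, by Mili\'cevi\'c-Viehmann \cite{MiV}, or if $w$ is of geometric Coxeter type, by Nie-Schremmer-Yu \cite{NSY}, who also describe the components as products. In general, however, the method does not tell whether a piece of smaller dimension is a component or lies in the closure of a larger piece.

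In this article we answer this question for all $b$ and all $w$ in the shrunken Weyl chambers, a subset of $\tW$ of density one. Such an element has a length additive factorization $w=d_1m_\lambda d_2$, where $m_\lambda$ is the longest element of a double coset $W_0t^\lambda W_0$, and $d_1,d_2$ lie in a finite set depending only on $G$. Let $\bs$ be the concatenation of reduced words for $\s^{-1}(d_2)$ and $d_1$. The galleries of type $\bs$ starting at $\CI$ form an affine space, which is a union of Deodhar cells $Y_e$. The galleries in $Y_e$ end in a single double coset $\CK t^{\mu(e)}\CK$. We put
\[
\hgt(e)=\operatorname{codim}Y_e+\<\mu(e),\rho\>,
\]
and call $e$ \emph{essential} if $Y_e$ is not contained in the closure of a cell of smaller height. The cells induce a decomposition $X_w(b)=\bigsqcup_eX_w(b)_e$, for which we prove the following.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:A}
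Let $w=d_1m_\lambda d_2$ be shrunken and let $b\in G(L)$.
\begin{enumerate}
\item Each non-empty piece $X_w(b)_e$ is equidimensional of dimension
\[
\ell(w)-\<\lambda+\nu(b),\rho\>-\tfrac12\de(b)-\hgt(e).
\]
\item The irreducible components of $X_w(b)$ are exactly the closures of the irreducible components of the pieces $X_w(b)_e$ with $e$ essential.
\item The number of $\BJ_b(F)$-orbits of components of $X_w(b)_e$ is an explicit number of reduction paths. It is at most $\dim (V_{\mu(e)}\otimes V_\lambda)(\lambda_b)$.
\item The stabilizer of every irreducible component of $X_w(b)$ is a very special parahoric subgroup of $\BJ_b(F)$.
\end{enumerate}
\end{theorem}

No regularity is assumed of $\lambda$ or of the Newton point $\nu(b)$. The essential cells depend on neither of them, so one finite list serves for all shrunken $w$ and all $b$. This list is defined by closure relations, which could a priori change with $p$, or between equal and mixed characteristic. Our second result is that it does not change.

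\begin{theorem}[Theorem \ref{thm:indep} and Corollary \ref{cor:indep}]\label{thm:B}
The set of essential cells depends only on the root datum and on $\bs$, and it can be computed over $\BC(\!(t)\!)$. Consequently, for shrunken $w$ and every $d$, the number of $\BJ_b(F)$-orbits of $d$-dimensional irreducible components of $X_w(b)$ depends only on the based root datum with its Frobenius action, on $w$, and on the Newton and Kottwitz points of $b$.
\end{theorem}

To prove Theorem \ref{thm:A}, we realize $X_w(b)$ as an open subset of a variety $X_P(b)$, which is attached to a $\CK$-equivariant map $f$ from a variety $P$ to the affine Grassmannian. For these varieties there is a form of the Chen-Zhu conjecture that includes the components of lower dimension.

\begin{theorem}[Theorem \ref{thm:local} and Corollary \ref{cor:CZ}]\label{thm:C}
For every such $P$ there is a graded representation $\bigoplus_jV_{P,j}$ of the dual group such that, for all $b$ and $j$, the irreducible components of $X_P(b)$ of dimension $j-\<\nu(b),\rho\>-\frac12\de(b)$ form exactly $\dim V_{P,j}(\lambda_b)$ orbits under $\BJ_b(F)$.
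\end{theorem}

The proof combines the purity of the Newton stratification with the dimension formula for $X_\mu(b)$. This idea is due to Viehmann \cite{Vie13}, and it has been used to prove equidimensionality, for instance in \cite{MiV}; see also \cite[\S6]{NSY} and \cite[\S5]{SV}. We show that for $X_P(b)$ it gives the exact local dimension at every point, even though this function is not constant.

For Theorem \ref{thm:B} we put the cells in families, using in mixed characteristic a family of the kind introduced by Bando \cite{Ban}. The difficulty is that a component might be absorbed by a larger one in the special fibre. We exclude this by means of an \'etale cohomology class coming from $K_2$, which is an analogue of the $2$-form on braid varieties studied by Mellit \cite{Mel}.

Our results do not cover the elements $w$ in the critical strips. Also, the essential cells are found by a finite computation with explicit varieties over $\BQ$; we do not give a closed combinatorial rule for them.

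Section \ref{sec:2} collects the known results that we use. The local dimension formula is proved in Section \ref{sec:3} and applied to $X_w(b)$ in Section \ref{sec:4}. Section \ref{sec:5} treats the independence of the local field.

\section{Preliminary}\label{sec:2}

\subsection{}\label{sec:2.1}
Let $k=\overline{\BF}_q$ and let $t$ be a uniformizer of $F$. Let $G$ be an adjoint reductive group over $\CO_F$, with maximal torus $T$ and opposite Borel subgroups $TU$ and $TU^-$. Let $\Phi$ be the set of roots, $\rho$ the half sum of the positive roots, $W_0$ the Weyl group, $w_0$ its longest element, and $\tW=X_*(T)\rtimes W_0$. Put $\CK=G(\CO_L)$, and let $\CI\subseteq\CK$ be the preimage of $TU^-(k)$.

We write $\Fl=LG/\CI$ and $\Gr=LG/\CK$. Since our statements are topological, we regard these as perfect ind-schemes in both characteristics \cite{Zhu17,BS}. A \emph{variety} is a separated reduced scheme of finite type over an algebraically closed field, or the perfection of one. For dominant $\mu$, the orbit $\Gr_\mu=\CK t^\mu\CK/\CK$ has dimension $\<\mu,2\rho\>$, and the longest element $m_\mu$ of $W_0t^\mu W_0$ has length $\ell(w_0)+\<\mu,2\rho\>$. We denote relative positions in $\Fl$ and $\Gr$ by $B\xrightarrow{w}B'$ and $x\xrightarrow{\mu}x'$.

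We will often use the following remark. Suppose that a connected group acts on an irreducible variety $Q$, and that $Q\to O$ is an equivariant map to an orbit with connected stabilizers. Then $Q\to O$ is an \'etale locally trivial fibration with irreducible fibres. Any base change of this map therefore induces a bijection on irreducible components.

Let $\mathfrak a$ be the base alcove. An element $w\in\tW$ is \emph{shrunken} if, for every root $\alpha$, some wall parallel to $\ker\alpha$ separates $\mathfrak a$ from $w\mathfrak a$. The next lemma is well known from the theory of the lowest two-sided cell, cf.\ \cite{Shi}.

\begin{lemma}\label{lem:factor}
There is a finite set $D\subseteq\tW$ such that every shrunken $w$ can be written as $w=d_1m_\lambda d_2$ with $d_1,d_2\in D$, $\lambda$ dominant, and $\ell(w)=\ell(d_1)+\ell(m_\lambda)+\ell(d_2)$.
\end{lemma}

\begin{proof}
The roots that are larger on $w\mathfrak a$ than on $\mathfrak a$ form a positive system $\Psi$, with Weyl chamber $C$. For a simple root $\alpha$ of $\Psi$, let $k_\alpha\le k'_\alpha$ be the smallest and the largest integer between $\alpha(\mathfrak a)$ and $\alpha(w\mathfrak a)$. Define special vertices $x,x'$ by $\alpha(x)=k_\alpha$ and $\alpha(x')=k'_\alpha$. Then $\mathfrak a\subseteq x-C$, $x'\in x+\overline C$ and $w\mathfrak a\subseteq x'+C$. Let $\mathfrak b$ and $\mathfrak b'$ be the alcoves at the tips of $x-C$ and $x'+C$. No wall is crossed twice along $\mathfrak a,\mathfrak b,\mathfrak b',w\mathfrak a$.

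As $G$ is adjoint, there are $d_1,d'\in\tW$ sending $(\mathfrak a,0)$ to $(\mathfrak b,x)$ and $(\mathfrak b',x')$. Let $\lambda$ be the dominant conjugate of $x'-x$. Then $d_1^{-1}d'\in W_0t^\lambda W_0$ has length $\sum_{\alpha\in\Psi}(\alpha(x'-x)+1)$, so it equals $m_\lambda$. Put $d_2=d'^{-1}w$. The distances from $x$ to $\mathfrak a$ and from $x'$ to $w\mathfrak a$ are bounded independently of $w$. Hence so are $\ell(d_1)$ and $\ell(d_2)$.
\end{proof}

\subsection{}\label{sec:2.2}
For $b\in G(L)$, let $[b]\in B(G)$ be its $\s$-conjugacy class, $\nu(b)$ its dominant Newton point and $\de(b)$ its defect. Put
\[
r(b)=\<\nu(b),\rho\>+\tfrac12\de(b).
\]
Let $V_\mu$ be the irreducible representation of highest weight $\mu$ of the dual group. Let $\lambda_b\in X_*(T)_\s$ be the best integral approximation of $\nu(b)$, as in \cite{HV18}. For a representation $V$, we write $V(\lambda_b)$ for the sum of the weight spaces $V(\eta)$ with $\eta\mapsto\lambda_b$. Finally, $X_\mu(b)=\{x\in\Gr\mid x\xrightarrow{\mu}b\s(x)\}$.

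\begin{theorem}\label{thm:Gr}
\begin{enumerate}
\item The scheme $X_\mu(b)$ is locally perfectly of finite type. It is empty unless $[b]\le[t^\mu]$, and it is equidimensional of dimension $\<\mu,\rho\>-r(b)$.
\item The irreducible components of $X_\mu(b)$ form $\dim V_\mu(\lambda_b)$ orbits under $\BJ_b(F)$. Their stabilizers are very special parahoric subgroups, that is, parahoric subgroups of maximal volume.
\end{enumerate}
\end{theorem}

The dimension formula is due to \cite{GHKR,Vie06,Ham,Zhu17}, and the equidimensionality to \cite{HaV,HV18,Tak}. For (2), see \cite{Nie,ZZ,HZZ}.

If $[b]\le[t^\mu]$, the maximal length of a chain from $[b]$ to $[t^\mu]$ in $B(G)$ is
\begin{equation}\label{eq:chain}
\ell([b],[t^\mu])=\<\mu-\nu(b),\rho\>+\tfrac12\de(b),
\end{equation}
see \cite{Chai} and \cite[\S6.1]{NSY}. Let $\CK_N$ be the $N$-th congruence subgroup of $\CK$.

\begin{theorem}\label{thm:Newton}
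\begin{enumerate}
\item Let $S$ be an irreducible variety and $h\in LG(S)$, with generic class $[b]$. Then all points of $S$ have class $\le[b]$. The locus of class $[b]$ is open, and its inclusion into $S$ is an affine morphism.
\item Let $R$ be the perfection of $k[\![\theta]\!]$. If $h\in LG(R)$ has class $[b]$ at both points of $\Spec R$, then $h=g^{-1}b\s(g)$ for some $g\in LG(R)$.
\item For $h$ in a given bounded subset of $G(L)$ and $N$ large, the class $[h]$ depends only on $h\CK_N$.
\item If $[b]\cap\CK t^\mu\CK$ is non-empty, it has codimension $\ell([b],[t^\mu])$ in $\CK t^\mu\CK$.
\end{enumerate}
\end{theorem}

Part (1) is the semicontinuity and purity of the Newton stratification, and (2) is the group-theoretic form of Katz's isogeny theorem. For both, over an arbitrary local field, see \cite[\S3]{Zhu25}; compare \cite{Vie13,HK}. Part (3) is \cite[Theorem A.1]{HeKR}. Part (4) follows from Theorem \ref{thm:Gr}(1) and \cite[Theorem 2.23]{HeCDM}, by which the codimension equals $\<\mu-\nu(b),2\rho\>-\dim X_\mu(b)$.

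\subsection{}\label{sec:2.3}
The facts in this subsection do not involve $\s$, and they also hold over $\BC(\!(t)\!)$. We refer to \cite{MV} and \cite[\S2]{Zhu17}.

For $\eta\in X_*(T)$, put $S_\eta=U(L)t^\eta\CK/\CK$. The closure of $S_\eta$ is the union of the $S_{\eta'}$ with $\eta'\le\eta$. The intersection $S_\eta\cap\Gr_\mu$ has $\dim V_\mu(\eta)$ irreducible components, all of dimension $\<\mu+\eta,\rho\>$. If $\xi+\eta$ is dominant, then $t^{-\xi}\CI t^{\xi+\eta}\CK=t^{-\xi}(U(L)\cap\CI)t^{\xi+\eta}\CK$. Hence, inside any given bounded subset of $\Gr$,
\begin{equation}\label{eq:S}
S_\eta\ \text{ coincides with }\ t^{-\xi}\CI t^{\xi+\eta}\CK/\CK\quad\text{for $\xi$ sufficiently dominant.}
\end{equation}
In particular, the intersection of $S_\eta$ with a Schubert variety is affine.

Consider the convolution $\{(x,x')\mid x\in\Gr_\mu,\ x\xrightarrow{\lambda}x'\}$. For dominant $\eta$, the locus where $x'\in\Gr_\eta$ has codimension at least $\<\mu+\lambda-\eta,\rho\>$. The number of its components of exactly this codimension is the multiplicity of $V_\eta$ in $V_\mu\otimes V_\lambda$.

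\subsection{}\label{sec:2.4}
A \emph{gallery of type} $(w_1,\dots,w_n)\in\tW^n$ is a sequence $B_0\xrightarrow{w_1}B_1\xrightarrow{w_2}\cdots\xrightarrow{w_n}B_n$ in $\Fl$. A \emph{word} is a type $\bs=(s_1,\dots,s_n,\tau)$ in which the $s_j$ are simple affine reflections and $\ell(\tau)=0$. Any type gives rise to a word with the same galleries: choose reduced expressions, and move the elements of length zero to the right.

Let $Y\cong\BA^n$ be the variety of galleries $(B_0,\dots,B_n,B_n\tau)$ of type $\bs$ with $B_0=\CI$. For such a gallery, define $v_j$ by $B_0\xrightarrow{v_j}B_j$. Then $v_0=1$, and each step $j$ is of one of three kinds:
\begin{itemize}
\item an ascent, if $v_j=v_{j-1}s_j>v_{j-1}$;
\item of type I, if $v_j=v_{j-1}>v_{j-1}s_j$;
\item of type II, if $v_j=v_{j-1}s_j<v_{j-1}$.
\end{itemize}
A sequence $e=(v_0,\dots,v_n)$ with these properties is a \emph{distinguished subexpression} of $\bs$ \cite{Deo}. Let $\lI(e)$ and $\lII(e)$ be the numbers of its steps of type I and II. The galleries with sequence $e$ form an $\CI$-stable locally closed subset
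\[
Y_e\cong\BG_m^{\lI(e)}\times\BA^{n-\lI(e)-\lII(e)},
\]
the \emph{Deodhar cell} of $e$. We recall the coordinates in \S\ref{sec:5.1}. Put $z(e)=v_n\tau$, and let $\mu(e)$ be the dominant cocharacter with $z(e)\in W_0t^{\mu(e)}W_0$. The end point map $Y_e\to\CI z(e)\CI/\CI$ has irreducible fibres of dimension $\lI(e)+\lII(e)$.

\begin{definition}\label{def:ess}
The \emph{height} of $e$ is $\hgt(e)=\lII(e)+\<\mu(e),\rho\>$. We call $e$ \emph{essential} if there is no $e'$ with $\hgt(e')<\hgt(e)$ and $Y_e\subseteq\overline{Y_{e'}}$. The set of essential $e$ is denoted by $\CE(\bs)$.
\end{definition}

\subsection{}\label{sec:2.5}
We fix a reduction tree for every $z\in\tW$, in the sense of \cite[\S2.4]{NSY}. It is built as follows. A vertex that is not of minimal length in its $\s$-conjugacy class is moved, by length preserving cyclic shifts, to an element $z'$ with $\ell(sz'\s(s))=\ell(z')-2$ for a simple reflection $s$. It then receives the successors $z'\s(s)$ and $sz'\s(s)$.

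By Deligne-Lusztig reduction, $X_z(b)$ is the disjoint union of $\BJ_b(F)$-stable locally closed pieces $X_{\ud p}$. They are indexed by the paths $\ud p$ from $z$ to a leaf $\mathrm{end}(\ud p)$ of class $[b]$. The irreducible components of $X_{\ud p}$ form a single $\BJ_b(F)$-orbit and have dimension
\[
d(\ud p)=\ell(\ud p)+\ell(\mathrm{end}(\ud p))-\<\nu(b),2\rho\>,
\]
where $\ell(\ud p)$ is the number of edges. See \cite[Corollary 2.5.3]{GH} and \cite[Theorem 4.8]{He14} with its proof.

\section{The Local Dimension Formula}\label{sec:3}

\subsection{}
Let $P$ be a variety on which $\CK$ acts through some quotient $\CK/\CK_N$, and let $f:P\to\Gr$ be equivariant. We define
\[
X_P(b)=\{[g,p]\in LG\times^{\CK}P\mid g f(p)=b\s(g)\CK\}.
\]
For $P=\Gr_\mu$ this is $X_\mu(b)$. If $Q\subseteq P$ is irreducible, locally closed and $\CK$-stable, let $\Gr_{\mu_Q}$ be the orbit containing the image of its generic point. Put
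\[
\delta(Q)=\dim Q-\<\mu_Q,\rho\>,\qquad \delta_P(p)=\max\{\delta(Q)\mid p\in\overline Q\}.
\]

Choose a finite decomposition $P=\bigsqcup_eP_e$ into irreducible, locally closed, $\CK$-stable subsets, each mapping onto a single orbit $\Gr_{\mu(e)}$. If the generic point of $Q$ lies in $P_e$, then $\delta(Q)\le\delta(P_e)$. Hence
\[
\delta_P(p)=\max\{\delta(P_e)\mid p\in\overline{P_e}\},
\]
and $\delta_P$ is upper semicontinuous. We call $P_e$ \emph{essential} if $\delta_P$ takes the value $\delta(P_e)$ at some point of $P_e$, and hence on a dense open subset of it.

By \S\ref{sec:2.1}, the map $P_e\to\Gr_{\mu(e)}$ is a fibration with irreducible fibres of dimension $\dim P_e-\<\mu(e),2\rho\>$. After choosing local lifts from $\Gr$ to $LG$, the projection $X_{P_e}(b)\to X_{\mu(e)}(b)$ becomes a base change of this map. Theorem \ref{thm:Gr} and \S\ref{sec:2.3} therefore give the following.

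\begin{lemma}\label{lem:stratum}
\begin{enumerate}
\item $X_{P_e}(b)$ is equidimensional of dimension $\delta(P_e)-r(b)$. Its irreducible components are in $\BJ_b(F)$-equivariant bijection with those of $X_{\mu(e)}(b)$.
\item $P_e\cap f^{-1}(S_\eta)$ has $\dim V_{\mu(e)}(\eta)$ irreducible components, all of dimension $\delta(P_e)+\<\eta,\rho\>$.
\end{enumerate}
\end{lemma}

We use purity through the following standard argument.

\begin{lemma}\label{lem:chain}
Let $S$ be an irreducible variety, partitioned into finitely many locally closed strata indexed by a poset. Assume the following for every irreducible closed $Z\subseteq S$, with generic index $\beta$: all points of $Z$ have index $\le\beta$, and the locus $Z_\beta$ of index $\beta$ is open in $Z$ with affine inclusion. Then every point $s\in S$ lies on an irreducible closed subset whose generic index is that of $s$, and whose codimension is at most the maximal length of a chain from the index of $s$ to the generic index of $S$.
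\end{lemma}

\begin{proof}
Start with $Z=S$. The complement of $Z_\beta$ in $Z$ has pure codimension one, because the inclusion is affine. As long as $s\notin Z_\beta$, replace $Z$ by a component of this complement through $s$. Each step lowers the dimension by one and strictly lowers the generic index.
\end{proof}

\subsection{}
We can now compute the local dimension at every point.

\begin{theorem}\label{thm:local}
\begin{enumerate}
\item For a closed point $x=[g,p]$ of $X_P(b)$, we have
\[
\dim_xX_P(b)=\delta_P(p)-r(b).
\]
\item For a closed point $p$ of $f^{-1}(S_\eta)$, we have $\dim_pf^{-1}(S_\eta)=\delta_P(p)+\<\eta,\rho\>$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $x$ lies in the closure of $X_{P_e}(b)$, then $p\in\overline{P_e}$. So Lemma \ref{lem:stratum} gives the inequality $\le$ in (1), and likewise in (2). For the converse inequalities, choose an irreducible closed $\CK$-stable $Q\ni p$ with $\delta(Q)=\delta_P(p)$.

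For (2), stratify $Q$ by the preimages of the $S_{\eta'}$. By \S\ref{sec:2.3}, Lemma \ref{lem:chain} applies, and the generic index is $\le\mu_Q$. We obtain an irreducible closed subset through $p$ that lies generically in $f^{-1}(S_\eta)$. Its dimension is at least $\dim Q-\<\mu_Q-\eta,\rho\>=\delta_P(p)+\<\eta,\rho\>$.

For (1), consider the $\CK$-torsor
\[
H=\{(p',h')\in P\times LG\mid h'\CK=f(p')\}
\]
over $P$. It contains the point $(p,h)$, where $h=g^{-1}b\s(g)$. For $N$ large, the class $[h']$ is a function on the variety $H_N=H/\CK_N$. The map $H\to H_N$ has sections over affine open subsets, so Theorem \ref{thm:Newton}(1) applies to the subvarieties of $H_N$. Put
\[
c=\dim\CK/\CK_N+\<\nu(b),\rho\>-\tfrac12\de(b).
\]

The preimage of $Q$ in $H_N$ is irreducible, and its generic class is $\le[t^{\mu_Q}]$. By Lemma \ref{lem:chain} and \eqref{eq:chain}, it contains an irreducible closed subset $Z$ through $(p,h)$, with generic class $[b]$, such that
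\[
\dim Z\ge\dim Q+\dim\CK/\CK_N-\ell([b],[t^{\mu_Q}])=\delta(Q)+c.
\]
Some dense open $Z^\circ\subseteq Z$ has class $[b]$ and lies over a single $P_e$. The cosets $h'\CK\subseteq\CK t^{\mu(e)}\CK$ are permuted transitively by $\s$-conjugation under $\CK$. By Theorem \ref{thm:Newton}(4), the class $[b]$ therefore meets each of them in codimension $\ell([b],[t^{\mu(e)}])$. Hence
\[
\dim Z\le\dim P_e+\dim\CK/\CK_N-\ell([b],[t^{\mu(e)}])=\delta(P_e)+c.
\]
Thus $\delta(P_e)\ge\delta_P(p)$. By Lemma \ref{lem:stratum}(1), it remains to show that $x$ lies in the closure of $X_{P_e}(b)$.

Let $R$ be the perfection of $k[\![\theta]\!]$. Choose a map $\Spec R\to Z$ sending the closed point to $(p,h)$ and the generic point into $Z^\circ$. Lift it to a point $(p_R,h_R)\in H(R)$ with special value $(p,h)$. By Theorem \ref{thm:Newton}(2), we have $h_R=g_R^{-1}b\s(g_R)$ with $g_R\in LG(R)$. The special value of $g_R$ lies in $\BJ_b(F)g$, so we may assume that it equals $g$. Then $[g_R,p_R]$ is an $R$-point of $X_P(b)$ with special value $x$ and generic value in $X_{P_e}(b)$.
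\end{proof}

Let $V_{P,j}$ be the direct sum of the $V_{\mu(e)}$ over the essential $P_e$ with $\delta(P_e)=j$.

\begin{corollary}\label{cor:CZ}
\begin{enumerate}
\item The irreducible components of $X_P(b)$ are the closures of the components of the $X_{P_e}(b)$ with $P_e$ essential. Their stabilizers are very special parahoric subgroups. Those of dimension $j-r(b)$ form $\dim V_{P,j}(\lambda_b)$ orbits.
\item The variety $f^{-1}(S_\eta)$ has exactly $\dim V_{P,j}(\eta)$ irreducible components of dimension $j+\<\eta,\rho\>$.
\end{enumerate}
\end{corollary}

\begin{proof}
Every component of $X_P(b)$ is the closure of a component $C$ of a unique $X_{P_e}(b)$. The closure of such a $C$ is a component if and only if $\dim_xX_P(b)=\dim C$ for some closed point $x=[g,p]$ of $C$. By Theorem \ref{thm:local}, this means that $\delta_P(p)=\delta(P_e)$, which forces $P_e$ to be essential.

Conversely, let $P_e$ be essential. The locus $P'_e\subseteq P_e$ where $\delta_P>\delta(P_e)$ is closed, $\CK$-stable and of smaller dimension. So $\dim X_{P'_e}(b)<\dim C$, and $C$ is not contained in $X_{P'_e}(b)$. This proves the first assertion. The rest of (1) follows from Lemma \ref{lem:stratum} and Theorem \ref{thm:Gr}(2). The proof of (2) is the same.
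\end{proof}

Part (2) only uses \S\ref{sec:2.3}. So it also holds for Laurent series fields of characteristic zero.

\subsection{}
For dominant $\lambda$, let $P*\Gr_\lambda=\{(p,x)\in P\times\Gr\mid f(p)\xrightarrow{\lambda}x\}$, mapping to $\Gr$ by the second projection.

\begin{lemma}\label{lem:conv}
We have $\delta_{P*\Gr_\lambda}(p,x)=\delta_P(p)+\<\lambda,\rho\>$. Moreover, the irreducible components of $X_{P_e*\Gr_\lambda}(b)$ form $\dim(V_{\mu(e)}\otimes V_\lambda)(\lambda_b)$ orbits.
\end{lemma}

\begin{proof}
Let $Q\ni p$ be irreducible, closed and $\CK$-stable. Then $Q*\Gr_\lambda$ is irreducible of dimension $\dim Q+\<\lambda,2\rho\>$, and it maps generically to $\Gr_{\mu_Q+\lambda}$. This gives the inequality $\ge$.

Conversely, let $Q'\ni(p,x)$ be irreducible, closed and $\CK$-stable, with generic point in $P_e*\Gr_\lambda$. Then $p\in\overline{P_e}$. The map $P_e*\Gr_\lambda\to\Gr_{\mu(e)}*\Gr_\lambda$ is a fibration with irreducible fibres. So by \S\ref{sec:2.3},
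\[
\dim Q'\le\dim P_e+\<\lambda,2\rho\>-\<\mu(e)+\lambda-\mu_{Q'},\rho\>,
\]
that is, $\delta(Q')\le\delta(P_e)+\<\lambda,\rho\>$. This proves the formula.

By the formula applied to $P_e$, the essential pieces of $P_e*\Gr_\lambda$ are those for which equality holds in the last estimate. By \S\ref{sec:2.3}, the number of such pieces over $\Gr_\eta$ is the multiplicity of $V_\eta$ in $V_{\mu(e)}\otimes V_\lambda$. Now apply Corollary \ref{cor:CZ}.
\end{proof}

\section{Main Result}\label{sec:4}

\subsection{}
Let $w=d_1m_\lambda d_2$ with $\ell(w)=\ell(d_1)+\ell(m_\lambda)+\ell(d_2)$. Let $\bs=(s_1,\dots,s_n,\tau)$ be a word for the type $(\s^{-1}(d_2),d_1)$. A point $B\in X_w(b)$ determines a unique gallery
\[
B\xrightarrow{d_1}B'\xrightarrow{m_\lambda}B''\xrightarrow{d_2}b\s(B).
\]
Define $B_0$ by $b\s(B_0)=B''$. Then $B_0\xrightarrow{\s^{-1}(d_2)}B\xrightarrow{d_1}B'$. Since we work with perfect schemes, this gives a $\BJ_b(F)$-equivariant isomorphism
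\begin{equation}\label{eq:shift}
X_w(b)\cong\{\text{galleries }(B_0,\dots,B_n,B_n\tau)\text{ of type }\bs\mid B_n\tau\xrightarrow{m_\lambda}b\s(B_0)\}.
\end{equation}
For a distinguished subexpression $e=(v_j)$ of $\bs$, let $X_w(b)_e$ be the locally closed subset where $B_0\xrightarrow{v_j}B_j$ for all $j$. Put
\[
d(e)=\ell(w)-\<\lambda,\rho\>-r(b)-\hgt(e).
\]

Extend $s_1,\dots,s_n$ to a word $\bs^+$ for the type $(\bs,m_\lambda)$. Consider the pairs $(e^+,\ud p)$, where $e^+$ is a distinguished subexpression of $\bs^+$ beginning with $e$, and $\ud p$ is a reduction path of $z(e^+)$ whose end has class $[b]$. Let $N(e,\lambda,b)$ be the number of such pairs with
\[
\lI(e^+)+\lII(e^+)+d(\ud p)=d(e).
\]
This number is computed inside $\tW$ from $\s$ and the Newton and Kottwitz points of $b$.

\begin{theorem}\label{thm:main}
Let $w$ be as above and $b\in G(L)$.
\begin{enumerate}
\item Each non-empty $X_w(b)_e$ is equidimensional of dimension $d(e)$.
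\item The irreducible components of $X_w(b)$ are exactly the closures of the irreducible components of the $X_w(b)_e$ with $e\in\CE(\bs)$.
\item The components of $X_w(b)_e$ form $N(e,\lambda,b)$ orbits under $\BJ_b(F)$, and $N(e,\lambda,b)\le\dim(V_{\mu(e)}\otimes V_\lambda)(\lambda_b)$.
\item The stabilizer of every irreducible component of $X_w(b)$ is a very special parahoric subgroup of $\BJ_b(F)$.
\end{enumerate}
In particular, the number of orbits of $d$-dimensional components of $X_w(b)$ is
\begin{equation}\label{eq:count}
\sum_{e\in\CE(\bs),\ d(e)=d}N(e,\lambda,b).
\end{equation}
\end{theorem}

\begin{proof}
Let $P=\CK\times^{\CI}Y$ be the variety of galleries of type $\bs$ with $B_0\in\CK/\CI$, and let $f$ send a gallery to $B_n\tau\CK$. The subsets $P_e=\CK\times^{\CI}Y_e$ form a decomposition as in Section \ref{sec:3}. They have the same closure relations as the $Y_e$, and
\[
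\delta(P_e)=\ell(w_0)+n-\hgt(e).
\]
So $P_e$ is essential if and only if $e\in\CE(\bs)$. Since $\ell(w)=n+\ell(w_0)+\<\lambda,2\rho\>$, we have $d(e)=\delta(P_e)+\<\lambda,\rho\>-r(b)$.

The scheme $X_{P*\Gr_\lambda}(b)$ consists of the galleries of type $\bs$ with $B_n\tau\CK\xrightarrow{\lambda}b\s(B_0)\CK$. As $\CI m_\lambda\CI$ is open in $\CK t^\lambda\CK$, the isomorphism \eqref{eq:shift} identifies $X_w(b)$ with a $\BJ_b(F)$-stable open subset of $X_{P*\Gr_\lambda}(b)$. Corollary \ref{cor:CZ} now gives (4). By Theorem \ref{thm:local} and Lemma \ref{lem:conv}, at a closed point $x$ with underlying gallery $p\in P$ we have
\begin{equation}\label{eq:locdim}
\dim_xX_w(b)=\delta_P(p)+\<\lambda,\rho\>-r(b).
\end{equation}
In the same way, $X_w(b)_e$ is open in $X_{P_e*\Gr_\lambda}(b)$. Since $\delta_{P_e}$ is constant, this gives (1). By Lemma \ref{lem:conv}, the components of $X_w(b)_e$ form at most $\dim(V_{\mu(e)}\otimes V_\lambda)(\lambda_b)$ orbits.

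If $e$ is not essential, then by \eqref{eq:locdim} the local dimension of $X_w(b)$ exceeds $d(e)$ at all closed points of $X_w(b)_e$. So this piece contains no generic point of $X_w(b)$. If $e$ is essential, the local dimension exceeds $d(e)$ only on $X_{P'_e*\Gr_\lambda}(b)$, with $P'_e$ as in the proof of Corollary \ref{cor:CZ}. This locus has dimension less than $d(e)$, again by Theorem \ref{thm:local} and Lemma \ref{lem:conv}. So it contains no component of $X_w(b)_e$, and (2) follows.

Finally, $X_w(b)_e$ is the disjoint union of pieces indexed by the $e^+$ beginning with $e$. The piece of $e^+$ maps to $X_{z(e^+)}(b)$ by sending a gallery to $B_0$. By \S\ref{sec:2.1} and \S\ref{sec:2.4}, this is a fibration with irreducible fibres of dimension $\lI(e^+)+\lII(e^+)$. Using \S\ref{sec:2.5}, we obtain a decomposition of $X_w(b)_e$ indexed by the pairs $(e^+,\ud p)$, in which each piece has a single orbit of components. By (1), the pieces that contribute components are those of dimension $d(e)$. This proves (3).
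\end{proof}

\begin{corollary}
The variety $X_w(b)$ is equidimensional if and only if all $e\in\CE(\bs)$ with $N(e,\lambda,b)\neq0$ have the same height.
\end{corollary}

\begin{example}
Let $G=\mathrm{PGL}_4$, $d=s_2s_1s_3s_0$ and $w=d\,m_\lambda d^{-1}$, with $\lambda$ any dominant cocharacter. Then $\bs=(s_0,s_3,s_1,s_2,s_2,s_1,s_3,s_0)$ and $\tau=1$. There are six distinguished subexpressions. With $\vartheta$ the highest coroot, they have the following invariants.
\[
\begin{array}{c|cccccc}
z(e)&s_0s_\vartheta s_0&s_0s_1s_3s_0&s_0s_1s_0&s_0s_3s_0&s_0&1\\ \hline
\lII(e)&0&1&2&2&3&4\\
\mu(e)&2\vartheta&(1,1,-1,-1)&\vartheta&\vartheta&\vartheta&0\\
\hgt(e)&6&5&5&5&6&4
\end{array}
\]
The cell of $s_0s_3s_0$ is dense in the affine space on which the fifth and sixth steps have type II. So its closure contains the cell of $s_0$, which is therefore not essential. The other five cells are essential for dimension reasons.

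Let $b$ be basic with the same Kottwitz point as $w$. The piece with $z(e)=1$ is non-empty, because $X_{m_\lambda}(b)$ is \cite[Theorem 10.1]{He14}. For $z(e)=s_0s_1s_0$ or $s_0s_3s_0$, the image of $z(e)m_\lambda$ in $W_0$ is a $4$-cycle. So $z(e)m_\lambda$ is basic, and these pieces are non-empty as well. Thus $X_w(b)$ has components of dimension $\dim X_\lambda(b)+10$ and of dimension $\dim X_\lambda(b)+9$, for every $\lambda$.
\end{example}

\section{Independence of the Local Field}\label{sec:5}

Definition \ref{def:ess} only involves the split group $G_{\CO_L}$. It makes sense over any complete discretely valued field with algebraically closed residue field, and it is unaffected by enlarging the residue field. In this section, $G$ denotes the split form over $\BZ$.

\begin{theorem}\label{thm:indep}
The set $\CE(\bs)$ is the same over $L$ as over $\BC(\!(t)\!)$.
\end{theorem}

Together with \eqref{eq:count} and Lemma \ref{lem:factor}, this gives the following.

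\begin{corollary}\label{cor:indep}
For shrunken $w$, the number of $\BJ_b(F)$-orbits of $d$-dimensional irreducible components of $X_w(b)$ depends only on $d$, on the based root datum with its Frobenius action, on $w$, and on the Newton and Kottwitz points of $b$.
\end{corollary}

\subsection{}\label{sec:5.1}
We treat two families simultaneously. Each consists of a strictly henselian base $R_0$, a class of $R_0$-algebras $R$, and a ring $\CO_R$ for every such $R$.
\begin{itemize}
\item[(A)] $R_0=W(k)$, the algebra $R$ is reduced, and $\CO_R=R[\![t]\!]$.
\item[(B)] $F$ has characteristic zero and uniformizer $\pi$, the base $R_0$ is the perfection of $k[\![\theta]\!]$, the algebra $R$ is perfect, and $\CO_R=W_{\CO_F}(R)[\![t]\!]/(\pi-[\theta]t)$.
\end{itemize}
Let $u\mapsto[u]$ be the inclusion of $R$ in (A), and the Teichm\"uller map in (B). In both cases, every element of $\CO_R$ is uniquely a series $\sum_{j\ge0}[u_j]t^j$. Put $A_R=\CO_R[1/t]$. At the closed point of $\Spec R_0$ we get the field $k(\!(t)\!)$. At a geometric generic point $\Spec k'$ we get $k'(\!(t)\!)$ of characteristic zero in (A), and $W_{\CO_F}(k')[1/\pi]$ in (B). So it suffices to compare $\CE(\bs)$ on the two fibres of each family.

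Let $\CI(R)$ and $\CI^+(R)$ be the preimages of $TU^-(R)$ and $U^-(R)$ in $G(\CO_R)$. We embed $T(R)$ into $T(\CO_R)$ by means of $[\,\cdot\,]$, so that $\CI(R)=T(R)\CI^+(R)$. For a simple affine reflection $s$, let $\phi_s:\mathrm{SL}_2(\CO_R)\to G(A_R)$ be the associated homomorphism, and put
\[
x_s(u)=\phi_s\begin{pmatrix}1&[u]\\0&1\end{pmatrix}\in\CI^+(R),\qquad
\dot s=\phi_s\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
There is a homomorphism $\psi_s:\CI^+(R)\to R$ with $\psi_s(x_s(u))=u$, whose kernel is normalized by $\dot s$. In every geometric fibre, $Y$ is identified with $\BA^n$ through the partial products of
\[
m(y)=x_{s_1}(y_1)\dot s_1\cdots x_{s_n}(y_n)\dot s_n .
\]

We claim that the Deodhar cells are the fibres of locally closed subschemes $Y_e\cong\BG_m^{a}\times\BA^{n-a-\lII(e)}$ of $\BA^n_{R_0}$ (perfected in case (B)), where $a=\lI(e)$. We also claim that over $Y_e$,
\begin{equation}\label{eq:cell}
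m(y)=i\,\gamma_1(u_1)\cdots\gamma_a(u_a)\,\dot v\,i'.
\end{equation}
Here $i,i'\in\CI^+$, the $\gamma_j$ are coroots, the $u_j$ are the coordinates of $\BG_m^a$, and $\dot v$ is a lift of $v_n$ defined over $R_0$.

We argue by induction on $n$. Multiply \eqref{eq:cell} by $x_s(y)\dot s$, and use $u=y+\psi_s(i')$ as the new coordinate. Then $i'x_s(y)\dot s=x_s(u)\dot s\,i''$ with $i''\in\CI^+$. If $v_ns>v_n$, then $\dot vx_s(u)\dot v^{-1}\in\CI^+$ can be moved to the left, and the step is an ascent. If $v_ns<v_n$, then the locus $u=0$ is the step of type II. The locus where $u$ is invertible is the step of type I, because of the identity
\begin{equation}\label{eq:SL2}
\begin{pmatrix}1&[u]\\0&1\end{pmatrix}\begin{pmatrix}0&-1\\1&0\end{pmatrix}
=\begin{pmatrix}1&0\\ [u]^{-1}&1\end{pmatrix}\begin{pmatrix}[u]&0\\0&[u]^{-1}\end{pmatrix}\begin{pmatrix}1&-[u]^{-1}\\0&1\end{pmatrix},
\end{equation}
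in which $\dot v$ conjugates the image of the first factor on the right into $\CI^+$. This proves the claims.

Write $e'\prec e$ if, at the first step where they differ, $e'$ has type I and $e$ has type II. This is a total order. The construction shows:
\begin{itemize}
\item[($*$)] If $e\ne e'$ and $Y_e$ meets $\overline{Y_{e'}}$, then $e'\prec e$. In this case, both cells lie in a locally closed subscheme carrying a function $u$ that is invertible on $Y_{e'}$ and zero on $Y_e$.
\end{itemize}

\subsection{}
Let $l\ne p$ be an odd prime. We write $H^*$ for \'etale cohomology with coefficients in $\BF_l\cong\mu_l$, and $(u)\in H^1(R)$ for the Kummer class of a unit $u$. Since $R_0$ is strictly henselian, $H^*(Y_e)$ is the exterior algebra on $(u_1),\dots,(u_a)$.

Let $\CG(R)\subseteq G(A_R)$ be the subgroup generated by $T(A_R)$ and the root subgroups. It contains $\CI(R)$ and the $\dot s$. For cocharacters $\gamma,\gamma'$ put $\kappa(\gamma,\gamma')=\sum_{\alpha\in\Phi}\<\gamma,\alpha\>\<\gamma',\alpha\>$.

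\begin{lemma}\label{lem:ext}
There is a central extension of $\CG(R)$ by $H^2(R)$, functorial in $R$, that splits over $\CI^+(R)$, and in which lifts of $\gamma(u)$ and $\gamma'(u')$ have commutator $\kappa(\gamma,\gamma')\,(u)\cup(u')$.
\end{lemma}

\begin{proof}
We first construct a functorial map $H^2(A_R)\to H^2(R)$ whose composite with $H^2(\CO_R)\to H^2(A_R)$ is reduction modulo $t$. For any ring $R$ with $l\in R^\times$, we have $H^2(R[\![t]\!])=H^2(R)$ and
\[
H^2(R(\!(t)\!))=H^2(R)\oplus\bigl((t)\cup H^1(R)\bigr).
\]
Indeed, by \cite[\S2.3]{BC} we may replace $R[\![t]\!]$ by the henselization of $R[t]$ along $t$. The claim then follows from the affine analogue of proper base change and from purity for the zero section of $\BA^1_R$. In case (A) we take the first projection.

In case (B), let $R^\flat$ be the $t$-adic completion of $R[t^{1/p^\infty}]$. The ring $R^\sharp=W_{\CO_F}(R^\flat)/(\pi-[\theta t])$ is perfectoid with tilt $R^\flat$, and it is an $\CO_R$-algebra via $t\mapsto[t]$. \'Etale cohomology is invariant under tilting \cite[Theorem 2.2.7]{CS}, under perfection, and under completion as above. This identifies the map $H^2(R^\sharp)\to H^2(R^\sharp[1/t])$ functorially with $H^2(R[\![t]\!])\to H^2(R(\!(t)\!))$. We compose $H^2(A_R)\to H^2(R^\sharp[1/t])$ with the first projection.

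The adjoint representation maps $\CG(R)$ to the stable elementary group $E(A_R)$. We pull back the central extension $\mathrm{St}(A_R)\to E(A_R)$, and push it out along
\[
K_2(A_R)\to H^2(A_R)\to H^2(R).
\]
The first map is the Chern class of \cite{Sou}, with the sign chosen such that $\{u,u'\}\mapsto(u)\cup(u')$. Lifts of diagonal matrices $(a_j)$ and $(a'_j)$ of determinant one have commutator $\prod_j\{a_j,a'_j\}$ \cite[\S8]{Mil}. This gives the commutator formula.

The restriction of the extension to $\CI^+(R)$ is obtained from $\mathrm{St}(R)\to E(R)$ by reduction modulo $t$. The image of $\CI^+(R)$ in $E(R)$ consists of unitriangular matrices, over which the Steinberg extension splits \cite[\S9]{Mil}.
\end{proof}

We use the following preferred lifts, denoted by a tilde.

(a) The splitting over $\CI^+(R)$. Over a group generated by $l$-divisible subgroups, a splitting is unique. Let $g\in T(R)\dot v$, with $\dot v$ a product of elements $\dot s$. Then $\CI^+(R)\cap g\CI^+(R)g^{-1}$ is generated by $T(1+t\CO_R)$ and groups $U_\alpha(t^j\CO_R)$, which are $l$-divisible. So the splitting is functorial, and it is respected by conjugation by $g$ wherever this makes sense.

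(b) The group $H^2$ vanishes for $\Spec R_0$, and for $\BA^n$ and $\BG_m$ over $R_0$. So an element of $\CG$ defined over one of these schemes has a unique lift, and identities between such elements also hold for their lifts. This applies to $\dot v$, $m(y)$, $\gamma(u)$ and \eqref{eq:SL2}.

(c) Let $c$ be the commutator pairing on the preimage of $T(R)$. Multiplying the product $xx'$ by the central element $-\frac12c(x,x')$ defines a commutative group law on this preimage. For this law, the lift of $\gamma(u)$ is additive in $\gamma$ by (b). Its failure to be multiplicative in $u$ is a class in $H^2(\BG_m^2)=\BF_l\cdot(u)\cup(u')$ that is symmetric in $u$ and $u'$, hence zero. As $T(R)=X_*(T)\otimes R^\times$, we obtain functorial lifts $\tilde h$ of all $h\in T(R)$, such that $\tilde h\tilde h'$ is $\widetilde{hh'}$ times the central element $\frac12c(h,h')$.

\subsection{}
In this subsection, let $\bs$ be any word with $\tau=1$. Let $Z\subseteq\BA^n_{R_0}$ be the reduced closed subscheme where $m(y)\in\CI$. It parametrizes closed galleries, and it is the union of the cells $Y_e$ with $v_n=1$. For these cells, $\lI(e)+2\lII(e)=n$.

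\begin{lemma}\label{lem:top}
Let $Y_e\subseteq Z$ and $a=\lI(e)$. For all sufficiently large $l$, the class $(u_1)\cup\dots\cup(u_a)\in H^a(Y_e)$ is the restriction of a class in $H^a(Z)$.
\end{lemma}

\begin{proof}
Over $Z$ we can write $m(y)=hi$ with $h\in T$ and $i\in\CI^+$. Define $\omega\in H^2(Z)$ by $\widetilde{m(y)}=\omega\,\tilde h\,\tilde i$. By (a) and (b), every step in the proof of \eqref{eq:cell} is valid for the preferred lifts. For $Y_e\subseteq Z$, the element $\dot v$ lies in $\CI(R_0)$, and the units of $R_0$ have trivial Kummer class. So (c) gives
\[
\omega|_{Y_e}=\frac12\sum_{j<j'}\kappa(\gamma_j,\gamma_{j'})\,(u_j)\cup(u_{j'}),\qquad
(\chi(h))|_{Y_e}=\sum_j\<\gamma_j,\chi\>\,(u_j)
\]
for all $\chi\in X^*(T)$.

We view $\omega|_{Y_e}$ as an alternating form on $\BF_l^a$, say of rank $2r$, and the classes $(\chi(h))|_{Y_e}$ as linear forms. Suppose that $x\ne0$ is killed by all these linear forms, that is, $\sum_jx_j\gamma_j=0$. Let $j$ be minimal with $x_j\ne0$. The pairing of the $j$-th basis vector with $x$ is
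\[
\frac12\sum_{j'>j}\kappa(\gamma_j,\gamma_{j'})x_{j'}=-\frac12\kappa(\gamma_j,\gamma_j)x_j,
\]
which is non-zero for large $l$. So $x$ is not in the radical of $\omega|_{Y_e}$. It follows that there are characters $\chi_1,\dots,\chi_{a-2r}$ whose linear forms restrict to a basis of the dual of the radical. For $l>a$, the class $\omega^r\cup(\chi_1(h))\cup\dots\cup(\chi_{a-2r}(h))$ then restricts to a generator of $H^a(Y_e)$.
\end{proof}

Let $\zeta_e$ be the generic point of the special fibre of $Y_e$. It has codimension $\lII(e)+1$ in $\BA^n_{R_0}$.

\begin{lemma}\label{lem:nobreak}
Let $Y_e$ and $Y_{e'}$ be distinct cells in $Z$ with $\lII(e)=\lII(e')$. Then $\zeta_e\notin\overline{Y_{e'}}$.
\end{lemma}

\begin{proof}
Otherwise, $\zeta_e$ is a point of codimension one of $\overline{Y_{e'}}$. By normalization, we find a discrete valuation $v$ on the function field of $Y_{e'}$ that is centred at $\zeta_e$, and whose residue field $k(v)$ is finite over $k(\zeta_e)$. In case (B) we do this on a model of finite type, which has the same \'etale cohomology. By ($*$), there is a unit $u$ on $Y_{e'}$ with $v(u)>0$. Choose $l$ large and prime to $v(u)\,[k(v):k(\zeta_e)]$.

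Put $a=\lI(e)=\lI(e')$, and let $\Omega\in H^a(Z)$ be the class given by Lemma \ref{lem:top} for $e$. Taking successive residues along $u_1,\dots,u_a$ shows that $\Omega$ is non-zero over $k(\zeta_e)$. By the choice of $l$, it remains non-zero over $k(v)$. On the other hand,
\[
\Omega|_{Y_{e'}}\cup(u)\in H^{a+1}(Y_{e'})=0.
\]
Since $\Omega$ is defined over the valuation ring of $v$, the residue of this class at $v$ is $\pm v(u)\,\Omega|_{k(v)}\ne0$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:closed}
The special fibre and the geometric generic fibre of $Z$ have the same number of irreducible components.
\end{proposition}

\begin{proof}
In each fibre, the components are the closures of those cells that do not lie in the closure of another cell. We show that these are the same cells in both fibres.

Suppose that $Y_e$ lies in the closure of another cell $Y_{e'}\subseteq Z$ in the generic fibre. Then $\lII(e')<\lII(e)$. The special fibre of $\overline{Y_{e'}}$ contains $\zeta_e$ and has pure codimension $\lII(e')$ in $\BA^n_k$. So $Y_e$ does not give a component of the special fibre.

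Conversely, suppose that $Y_e$ does not give a component of the special fibre. Then there are cells $Y_{e'}\subseteq Z$ with $e'\ne e$, $\lII(e')\le\lII(e)$ and $\zeta_e\in\overline{Y_{e'}}$. Take the last one for the order $\prec$. By Lemma \ref{lem:nobreak}, $\lII(e')<\lII(e)$. As $Y_{e'}$ is affine, its boundary has pure codimension one in $\overline{Y_{e'}}$. Let $C$ be a component of the boundary through $\zeta_e$, and let $Y_{e''}$ be the cell containing its generic point. Then $e'\prec e''$ and
\[
\lII(e'')\le\operatorname{codim}C=\lII(e')+1\le\lII(e).
\]
By the choice of $e'$, we get $e''=e$. So equality holds throughout, and $\overline{Y_e}=C\subseteq\overline{Y_{e'}}$. Thus $Y_e$ does not give a component of the generic fibre.
\end{proof}

\subsection{}
We return to an arbitrary word $\bs$.

\begin{proof}[Proof of Theorem \ref{thm:indep}]
Let $\CE_0$ and $\CE_1$ be the sets of essential subexpressions for the special and the geometric generic fibre of one of the two families.

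We first show that $\CE_0\subseteq\CE_1$. Suppose that $Y_e\subseteq\overline{Y_{e'}}$ in the generic fibre, with $\hgt(e')<\hgt(e)$. Take a component of the special fibre of $\overline{Y_{e'}}$ through $\zeta_e$, and let $Y_{e''}$ contain its generic point. Then $\lII(e'')\le\lII(e')$. The integer $\<\mu(e'),2\rho\>$ is the order of the pole of $m(y)\dot\tau$, for $y\in Y_{e'}$, on the Weyl module of highest weight $2\rho$. This order cannot increase under specialization. Hence $\hgt(e'')\le\hgt(e')<\hgt(e)$, and so $e\notin\CE_0$.

Now let $f:P=\CK\times^{\CI}Y\to\Gr$ be as in the proof of Theorem \ref{thm:main}. By Corollary \ref{cor:CZ}(2), the number of irreducible components of $f^{-1}(S_\eta)$ in the fibre $j\in\{0,1\}$ is
\begin{equation}\label{eq:sum}
\sum_{e\in\CE_j}\dim V_{\mu(e)}(\eta).
\end{equation}
If there were some $e\in\CE_1\setminus\CE_0$, the two sums would differ for $\eta=\mu(e)$. So it suffices to show that they agree for such $\eta$.

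Choose $\xi$ so dominant that \eqref{eq:S} holds on the image of $f$ in both fibres. Let $Z$ be the scheme of closed galleries at $\CI$ of type
\[
(t^\xi,\ w_0,\ w_0,\ s_1,\dots,s_n,\ \tau,\ w_0,\ w_0,\ t^{-\xi-\eta}).
\]
We work in one fibre. The group $\CI$ acts transitively, with connected stabilizers, on the possible second entries of the gallery. So the number of components does not change if we fix this entry to be $t^\xi\CI$. After translation by $t^{-\xi}$, the remaining data are:
\begin{itemize}
\item a gallery $(B_0,\dots,B_n,B_n\tau)$ in $f^{-1}(S_\eta)$;
\item a point $B'\in t^{-\xi}\CI t^{\xi+\eta}\CI/\CI$ with the same image in $\Gr$ as $B_n\tau$;
\item a flag in position $w_0$ to both $\CI$ and $B_0$, and a flag in position $w_0$ to both $B_n\tau$ and $B'$.
\end{itemize}
The choice of $B'$ is a fibration in affine spaces. Each of the last two choices is a fibrewise non-empty open subset of a bundle of flag varieties. So the fibre of $Z$ has the same number of irreducible components as $f^{-1}(S_\eta)$. By Proposition \ref{prop:closed}, the two sums \eqref{eq:sum} agree.
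\end{proof}

\end{document}
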